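\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{stp}[teo]{}
\newtheorem{rmk}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Lacunary sets of rational points on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a curve of genus $g\geq2$ over a number field, with Mordell--Weil rank $r$. We show that the N\'eron--Tate heights of the rational points of $C$ meet at most $c(g)+17000\,r\log_2g$ dyadic intervals. The bound is independent of the curve and of the field. It holds for every set of algebraic points of rank $r$, and for such sets its order in $r$ is optimal; earlier bounds were exponential. We also show that the longest sequence of points of rank at most $r$ with rapidly increasing heights has exactly $r+\lfloor(r-1)/(g-1)\rfloor$ terms.
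\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth, connected, projective curve of genus $g\geq2$ over $\Qb$, and let $J$ be its Jacobian. A divisor class $\xi$ such that $(2g-2)\xi$ is canonical gives an Abel map
$$
j\colon C\longrightarrow J;\qquad x\mapsto x-\xi.
$$
Write $|x|^2$ for the N\'eron--Tate height of $j(x)$. The \emph{rank} of a set $X\subseteq C(\Qb)$ is the dimension of the span of $j(X)$ in $J(\Qb)\otimes\RR$. For instance, if $C$ is defined over a number field $K$, the rank of $C(K)$ is at most that of $J(K)$.

A set $X$ of finite rank $r$ is finite, and Mazur asked for a bound on its size in terms of $g$ and $r$. Dimitrov, Gao and Habegger \cite{DGH} and K\"uhne \cite{K} obtained one, building on work of Mumford \cite{M}, Vojta \cite{V}, Bombieri \cite{B} and R\'emond \cite{R00}. Yu, Yuan and Zhou \cite{YYZ} made it explicit, proving that
$$
\#X\leq10^{13}g^8\Big(1+\frac{3\log g}{g}\Big)^r.
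$$
All of these bounds are exponential in $r$, whereas the heuristics in \cite{S} suggest a much slower growth.

The exponential comes from covering $\RR^r$ by narrow cones. Within one cone, Vojta's inequality forces the large heights to be comparable. It says nothing about points in different cones. Thus, even the number $\delta(X)$ of dyadic intervals $[2^k,2^{k+1})$ that contain the height of a point of $X$ has only been bounded through the number of cones. To our knowledge, the best such bound is the one implicit in \cite{YYZ}. It involves the maximal size of a spherical code in $\RR^r$ with cosines at most $\sqrt{1.01/g}$, which is exponential in $r$. On the other hand, $r$ points of very different heights give $\delta(X)=r$. How fast can $\delta(X)$ really grow with the rank?

In this paper we show that the growth is linear. More precisely, Theorem~\ref{main} says that
$$
\delta(X)\leq c(g)+17000\,r\log_2g
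$$
for every curve $C$ of genus $g$ and every set $X$ of rank at most $r$. So $n$ points whose heights pairwise differ by a factor of at least $2$ generate a group of rank at least a constant multiple of $n$, once $n$ is large in terms of $g$.

For wider gaps we find the exact answer. By Theorem~\ref{exact}, a sequence of rank at most $r$ whose heights increase rapidly enough has at most
$$
r+\Big\lfloor\frac{r-1}{g-1}\Big\rfloor
$$
terms, and this length is attained on every curve.

Instead of cones we use a line bundle on a power $C^m$, with $m$ proportional to $r$, built from the Gram matrix of the points. Height inequalities for many points go back to Faltings \cite{F91} and R\'emond \cite{R05}, but there the required gaps grow with the number of points. Our main task is to make the gaps independent of $m$, and two steps achieve this.

First, we prove that the line bundle is big, with a margin independent of $m$, by selecting the points one at a time (Proposition~\ref{big}). Selection by a potential function is an idea of Batson, Spielman and Srivastava \cite{BSS}, and our recursion for volumes is analogous to the one for characteristic polynomials in \cite{MSS}. Second, we pass from big to nef by a form of Dyson's lemma (Proposition~\ref{nef}). Its error term is the one found by Esnault and Viehweg \cite{EV} on products of lines; see \cite{N} for products of curves. We give a short direct proof of the form we need. For the arithmetic we use Yuan's inequality and admissible metrics, as is done for two points in \cite{YYZ}.

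Some comments on the scope of these results are in order. We do not bound the number of points of $X$ within one dyadic interval. What we show is that any superlinear growth of $\#X$ must come from points of comparable height. Also, the field of definition is unrestricted here. Over a fixed number field, the Bombieri--Lang conjecture, a proof of which is announced in \cite{O2}, bounds $\#C(K)$ independently of $r$ \cite{CHM}; no such bound exists over $\Qb$. Finally, the abelian Zilber--Pink conjecture, a proof of which is announced in \cite{O1}, bounds the length of a rapidly increasing sequence by $gr/(g-1)$. The gaps obtained in this way depend on $C$ and on $r$, so they do not yield Theorem~\ref{main}. We use neither announcement.

The paper is organized as follows. In Section~2 we attach line bundles on powers of $C$ to symmetric matrices. In Section~3 we produce big ones, and in Section~4 nef ones. In Section~5 we derive a height inequality, which we apply in Section~6 to bound $\delta(X)$. Section~7 treats rapidly increasing sequences.

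\section{Line bundles on powers of the curve}

\emph{In what follows, $C$, $g$, $J$ and $j$ are as above, $\omega$ is the canonical bundle of $C$, and $H:=\max\{1,h_{\rm Fal}(C)\}$, where $h_{\rm Fal}$ is the stable Faltings height. The letters $c,c_1,c_2,\dots$ denote positive constants depending only on $g$; the value of $c$ may change from line to line.}

Line bundles are written additively. For numerical questions we extend scalars to $\CC$ without comment.

\begin{stp}(\emph{The theta bundle.})
Let $\theta$ be the line bundle on $J$ given by the sum of $g-1$ copies of $j(C)$. It is ample and symmetric, and $M:=j^*\theta$ has degree $g$. Let $\langle\ ,\ \rangle$ be the bilinear form on $J(\Qb)\otimes\RR$ for which $\langle p,p\rangle$ is the canonical height of $p$ with respect to $\theta$. For $x,y\in C(\Qb)$ we write $\langle x,y\rangle:=\langle j(x),j(y)\rangle$ and $|x|^2:=\langle x,x\rangle$.
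\end{stp}

\begin{stp}\label{matrices}(\emph{Matrices and weights.})
Let $S$ be a finite ordered set and $B$ a real symmetric $S\times S$ matrix. Let $L(B)$ be the pullback to $C^S$ of the $\RR$-line bundle
$$
\sum_iB_{ii}\,p_i^*\theta+\sum_{i<k}B_{ik}\big((p_i+p_k)^*\theta-p_i^*\theta-p_k^*\theta\big)
$$
on $J^S$, where the $p_i$ are the projections. By the theorem of the cube, if $b$ is an integer vector then $L(bb^T)$ is the pullback of $\theta$ under $x\mapsto\sum b_ij(x_i)$. Hence $L(B)$ is nef if $B\geq0$, and ample if $B>0$. Inequalities between matrices always refer to the associated quadratic forms.

A system of \emph{weights} is a vector $s\in\RR_{>0}^S$. We put
$$
a_i:=s_i^2\quad\text{and}\quad L_s(B):=L\big((s_is_kB_{ik})_{i,k}\big).
$$
For $T\subseteq S$, let $B_T$ be the corresponding principal submatrix. The restriction of $L_s(B)$ to any fiber of $C^S\to C^{S\smallsetminus T}$ is numerically equivalent to $L_s(B_T)$.
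\end{stp}

\begin{stp}(\emph{Volumes.})
For fixed weights, set
$$
\nu(B):=\frac{\vol L_s(B)}{|S|!\,\prod_{i\in S}ga_i},
$$
with $\nu:=1$ if $S$ is empty. Then $\nu(I)=1$, and $\nu(B)\leq\nu(B')$ if $B\leq B'$.

We will use two facts on an $n$-dimensional projective variety. Siu's inequality says that $\vol(A-E)\geq A^n-nA^{n-1}E$ for nef $\RR$-classes $A$ and $E$; see \cite{L}, Thm.~2.2.15 and Ex.~2.2.33. Fujita's theorem says that a big $\RR$-class $L$ pulls back, under a suitable birational morphism, to the sum of an effective class and an ample class $P$ with $P^n$ arbitrarily close to $\vol L$; see \cite{L}, Thm.~11.4.4.
\end{stp}

\section{Big classes}

\begin{lema}\label{border}
Let $B$ be a symmetric $S\times S$ matrix, where $d:=|S|\geq1$. Let $B^+$ be obtained from $B$ by adding an index $i$, with diagonal entry $b_0$ and off-diagonal column $b$. Let $\pi\colon Y\to C^S$ be a projective birational morphism, and $P$ an ample $\RR$-class on $Y$ such that $\pi^*L_s(B)-P$ is effective. Then
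$$
\nu(B^+)\geq\frac{b_0P^d-(d/g)\,P^{d-1}\cdot\pi^*L_s(bb^T)}{d!\,\prod_{k\in S}ga_k}.
$$
\end{lema}

\begin{proof}
We work on $C\times Y$ and omit pullbacks. Let $F$ be the class of a fiber over $C$. Then
$$
L_s(B^+)\equiv L_s(B)+\mathcal P+ga_ib_0F,
$$
where $\mathcal P$ is the contribution of $b$. Its class lies in $H^1(C)\otimes H^1(Y)$, so $\mathcal PF$, $\mathcal P^3$ and $\mathcal PP^d$ vanish. The Poincar\'e class on $C\times J$ has square $-2F\theta$; see \cite{ACGH}, Ch.~VIII, \S2. It follows that
$$
\mathcal P^2=-2a_i\,F\cdot L_s(bb^T),
$$
first for integral $s$ and $b$, and then in general, both sides being polynomial in $s$ and $b$.

Put $D:=P+\mathcal P+ga_ib_0F$. Then $\vol L_s(B^+)\geq\vol D$, and
$$
D^{d+1}=(d+1)ga_i\big(b_0P^d-(d/g)\,P^{d-1}L_s(bb^T)\big).
$$
It remains to see that $\vol D\geq D^{d+1}$. Choose $\eps>0$ such that $P-\eps L_s(I)$ is ample on $Y$. The matrix obtained by bordering $\eps I$ with $b$ and a large diagonal entry is positive. Hence $D+tF$ is ample for large $t$. Siu's inequality for $D+tF$ and $tF$ finishes the proof.
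\end{proof}

\begin{lema}\label{recursion}
Let $\Pi$ be an $N\times N$ orthogonal projection of rank at most $r$, and fix weights $s\in\RR_{>0}^N$. For $S\subseteq\{1,\dots,N\}$ and $y>0$, put
$$
V_S(y):=\nu(I-\Pi_S/y).
$$
Then $V_S$ is nondecreasing, with values in $[0,1]$. If $|S|<N$, then at each point where $V_S$ is differentiable,
\begin{equation}\label{rec}
\sum_{i\notin S}V_{S\cup\{i\}}(y)\geq\Big(N-|S|-\frac ry\Big)V_S(y)-\frac1gV_S'(y).
\end{equation}
\end{lema}

\begin{proof}
The first assertion holds because $\Pi_S\geq0$. If $S$ is empty, \eqref{rec} follows from $V_{\{i\}}(y)\geq1-\Pi_{ii}/y$ and $\tr\Pi\leq r$. If $V_S(y)=0$, it is trivial.

In the remaining case $L_s(I-\Pi_S/y)$ is big. Choose $\pi$ and $P$ for this class as in Lemma~\ref{border}. With $d:=|S|$ and $\Delta:=d!\prod_{k\in S}ga_k$, put
$$
p:=P^d/\Delta\quad\text{and}\quad q:=d\,P^{d-1}\cdot\pi^*L_s(\Pi_S)/\Delta.
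$$
Let $b_i:=(\Pi_{ki})_{k\in S}$. Since $\Pi^2=\Pi$,
$$
\sum_{i\notin S}b_ib_i^T\leq\sum_{i=1}^Nb_ib_i^T=\Pi_S.
$$
Apply Lemma~\ref{border} with $b_0=1-\Pi_{ii}/y$ and $b=-b_i/y$, and sum over $i\notin S$. We get
$$
\sum_{i\notin S}V_{S\cup\{i\}}(y)\geq\Big(N-d-\frac ry\Big)p-\frac q{gy^2}.
$$
Now let $z>y$. The class $P+(1/y-1/z)\pi^*L_s(\Pi_S)$ is nef, and $\pi^*L_s(I-\Pi_S/z)$ exceeds it by an effective class. Hence $V_S(z)\geq p+(1/y-1/z)q$, that is,
$$
\frac q{y^2}\leq\frac zy\cdot\frac{V_S(z)-p}{z-y}.
$$
Substitute this above. Let $p$ tend to $V_S(y)$, by Fujita's theorem, and then let $z$ tend to $y$.
\end{proof}

\begin{prop}\label{big}
Let $r\geq1$ be an integer, $m:=100r$ and $N:=1000r$. Let $u_1,\dots,u_N$ be unit vectors in $\RR^r$, and let $s\in\RR^N_{>0}$ be any weights. Then there are a subset $S\subseteq\{1,\dots,N\}$ with $m$ elements and a symmetric $S\times S$ matrix $B$ such that:
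\begin{enumerate}
\item $-I\leq B\leq I$, and $L_s(B)$ is big.
\item $\sum_{i,k\in S}B_{ik}\langle u_i,u_k\rangle\leq-m/100$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U$ be the Gram matrix of the $u_i$, and $\Pi$ the orthogonal projection onto its image. With the notation of Lemma~\ref{recursion}, put
$$
\phi(y):=y^{gr}e^{-3gmy}\quad\text{and}\quad W(S):=\int_0^\infty V_S(y)\phi(y)\,dy.
$$
Since $V_S$ is bounded and nondecreasing,
$$
\int_0^\infty V_S'\phi\,dy\leq-\int_0^\infty V_S\phi'\,dy
=g\int_0^\infty\Big(3m-\frac ry\Big)V_S\phi\,dy.
$$
When we integrate \eqref{rec} against $\phi$, the terms in $r/y$ therefore cancel, leaving
$$
\sum_{i\notin S}W(S\cup\{i\})\geq(N-|S|-3m)\,W(S).
$$
If $|S|<m$, then $N-|S|>9m$, so some $i\notin S$ satisfies $W(S\cup\{i\})\geq\frac23W(S)$. Starting from the empty set, we reach a set $S$ with $m$ elements and
\begin{equation}\label{Wlow}
W(S)\geq(2/3)^{100r}W(\emptyset)>e^{-41r}W(\emptyset).
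\end{equation}

Let $y_0:=9/100$. We claim that $V_S(y_0)>0$. Otherwise $V_S$ would vanish on $(0,y_0]$, and then
\begin{align*}
W(S)\leq\int_{y_0}^\infty\phi\,dy
&\leq e^{-2.7gmy_0}\int_0^\infty y^{gr}e^{-0.3gmy}\,dy\\
&=e^{-24.3gr}\,10^{gr+1}\,W(\emptyset).
\end{align*}
Since $g\geq2$, we have $10^{gr+1}\leq e^{3.5gr}$ and $20.8gr>41r$. This contradicts \eqref{Wlow}. So $B:=y_0I-\Pi_S$ satisfies (1).

As for (2), let $\pi_i$ be the $i$th column of $\Pi$, so that $\langle\pi_i,\pi_k\rangle=\Pi_{ik}$. Put $w_i:=\pi_i\otimes u_i$ and $w:=w_1+\cdots+w_N$. Then $\langle w_i,w\rangle=(\Pi U)_{ii}=1$ for each $i$, whence $\|w\|^2=N$. By the Cauchy--Schwarz inequality,
$$
\sum_{i,k\in S}\Pi_{ik}U_{ik}=\Big\|\sum_{i\in S}w_i\Big\|^2\geq\frac{m^2}N=\frac m{10}.
$$
Thus the sum in (2) is at most $y_0m-m/10=-m/100$.
\end{proof}

\section{Nef classes}

\begin{lema}\label{poly}
Let $R\in\CC[t_1,\dots,t_m]$ be nonzero, of degree at most $d_i$ in each $t_i$. Assume that $\sum v_i\partial_iR=0$ for certain nonzero constants $v_1,\dots,v_m$. Then $R$ contains a monomial $t^\beta$ with $\beta_i\leq\sum_{k>i}d_k$ for every $i$.
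\end{lema}

\begin{proof}
If $m=1$ then $R$ is constant. Suppose $m>1$, and put $\partial:=\sum_{k\geq2}v_k\partial_k$. Then $(v_1\partial_1)^eR=(-\partial)^eR$, which vanishes for $e>d_2+\cdots+d_m$. So the degree of $R$ in $t_1$ is at most $d_2+\cdots+d_m$. The leading coefficient of $R$ with respect to $t_1$ is killed by $\partial$, and we apply induction to it.
\end{proof}

\begin{prop}\label{nef}
Let $\kappa\geq2$, and let $s\in\RR_{>0}^m$ satisfy $a_i\geq\kappa a_{i+1}$ for $i<m$. Let $B\leq I$ be a symmetric matrix such that $L_s(B)$ is big. Then $L_s(B+(8g/\kappa)I)$ is nef.
\end{prop}

\begin{proof}
Bigness is open and nefness is closed, so we may assume that $s$ and $B$ are rational. Let $f=(f_1,\dots,f_m)\colon\Gamma\to C^m$ be a nonconstant map from a smooth projective curve. A big class is big on a general fiber of any projection. So, by \ref{matrices}, we may discard the indices for which $f_i$ is constant, and assume there are none.

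Put $L:=L_s(B)$. Choose a sufficiently divisible $n$ such that $nL$ has a nonzero section $\sigma$ and $nL_s(2I-B)$ is globally generated. Let $\mu$ be the least multiplicity of $\sigma$ at a point of $f(\Gamma)$. The terms of order $\mu$ of $\sigma$ along $f$ form a section of
\begin{equation}\label{sym}
f^*(nL)\otimes f^*\mathrm{Sym}^\mu\Omega^1_{C^m}
=\bigoplus_{|\beta|=\mu}\Big(nf^*L+\sum_i\beta_if_i^*\omega\Big).
\end{equation}
Choose $z\in\Gamma$ such that $\sigma$ has multiplicity $\mu$ at $f(z)$ and each $f_i$ is unramified at $z$. Let $t_i$ be a local parameter at $f_i(z)$, and let $R(t_1,\dots,t_m)$ be the initial form of $\sigma$ at $f(z)$. We check that Lemma~\ref{poly} applies to $R$, with $d_i:=2gna_i$.

First, the derivatives of order $\mu-1$ of a local equation of $\sigma$ vanish along $f$. Differentiating them along $f$ gives $\sum v_i\partial_iR=0$, where $v_i\neq0$ is the derivative of $t_i\circ f_i$ at $z$. (This is trivial if $\mu=0$.)

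Second, multiply $\sigma$ by a section of $nL_s(2I-B)$ that does not vanish at $f(z)$. This changes $R$ by a nonzero scalar, and the product lies in $\bigotimes_iH^0(C,2na_iM)$. Expand it using a product of local trivializations. If $t^\beta$ occurs in $R$, the coefficient of $\prod_{k\neq i}t_k^{\beta_k}$ in this expansion is a global section of $2na_iM$ vanishing to order exactly $\beta_i$ at $f_i(z)$. Hence $\beta_i\leq d_i$.

So $R$ contains a monomial $t^\beta$ with $\beta_i\leq\sum_{k>i}d_k\leq4gna_i/\kappa$ for each $i$. The corresponding summand of \eqref{sym} has a nonzero section, and thus nonnegative degree. Therefore
$$
\deg f^*L\geq-\frac{8g^2}\kappa\sum_ia_i\deg f_i=-\frac{8g}\kappa\deg f^*L_s(I).\qedhere
$$
\end{proof}

\section{A height inequality}

\begin{stp}\label{metrics}(\emph{Canonical metrics.})
Let $K$ be a number field over which $C$ has semistable reduction and over which $\xi$ and the points under consideration are defined. For each place $v$ of $K$, put $\eps_v:=[K_v:\QQ_v]/[K:\QQ]$, and let $\CC_v$ be the completed algebraic closure of $K_v$. Heights and arithmetic intersection numbers are formed with the weights $\eps_v$, so they do not depend on $K$. For adelic line bundles we refer to \cite{Z95}.

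Give $\theta$ its canonical adelic metric. It induces metrics on $M$ and, for rational $s$ and $B$, on $L_s(B)$; we indicate them by a bar. The height of $x=(x_1,\dots,x_m)$ with respect to $\ol L_s(B)$ is $\sum B_{ik}s_is_k\langle x_i,x_k\rangle$. The isomorphisms given by the theorem of the cube are isometries, so $\ol L_s(B)$ is nef if $B\geq0$. Recall that nef adelic line bundles have nonnegative intersection numbers on every subvariety.
\end{stp}

\begin{stp}\label{adm}(\emph{Admissible metrics.})
Let $\ol\omega$ be the admissible canonical bundle of Zhang \cite{Z93}. Let $G_v(x,y)$ be the admissible norm of the section $1$ of the line bundle of the diagonal of $C\times C$. Put $\gamma_v:=\sup\log G_v\geq0$ and $\gamma:=\sum\eps_v\gamma_v$. We need three known facts; for the first two, see \cite{Z93} and \cite{Y21}, \S2 and Appendix~A.

(a) The bundle $\ol\omega$ differs from $\frac{2g-2}g\ol M$ by a constant metric, and
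$$
h_{\ol\omega}(x)=\frac{2g-2}g|x|^2+\frac{\ol\omega^2}{4g(g-1)},
\qquad\ol M^2=\frac{g\,\ol\omega^2}{4g-4}.
$$
Moreover, $0\leq\ol\omega^2\leq cH$, by \cite{Y21}, Thm.~1.4.

(b) If a section $\sigma$ of a multiple of $M$ over $\CC_v$ has divisor $\sum y_k$, then $\|\sigma(y)\|_v=\alpha\prod G_v(y_k,y)$ for a constant $\alpha$. Here $\log\alpha$ is the mean of $\log\|\sigma\|_v$ for the admissible probability measure, so $\alpha\leq\|\sigma\|_{v,\sup}$. Also, if $t$ is a local parameter at $x$, then $\|dt(x)\|_v=\lim_{y\to x}|t(y)|_v/G_v(x,y)$.

(c) We have $\gamma\leq cH$. Indeed, at a finite place, $-\log G_v$ is the sum of a nonnegative intersection multiplicity and the Green function of the reduction graph. The latter is bounded by the length of the graph. So $[K:\QQ]\eps_v\gamma_v\leq\delta_v\log Nv$, where $\delta_v$ is the number of nodes in the fiber of the minimal regular model. At an infinite place, Faltings' invariant $\delta_v$ satisfies $\delta_v\geq-c$ and $\gamma_v\leq c\max\{1,\delta_v\}$, by \cite{W}, Cors.~1.2 and~1.5. It remains to apply the arithmetic Noether formula and the nonnegativity of the self-intersection of the Arakelov canonical bundle \cite{F84}.
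\end{stp}

\emph{In the next two lemmas, $s\in\RR_{>0}^m$ and $B$ are rational, $-I\leq B\leq2I$, and $\ol L:=\ol L_s(B)$.}

Let $\sigma$ be a section of a line bundle on $C^m$, expanded at a point $x$ in local parameters $t_1,\dots,t_m$ of the factors. We call $\beta$ a \emph{minimal exponent} of $\sigma$ at $x$ if $t^\beta$ occurs in the expansion but no proper divisor of $t^\beta$ does.

\begin{lema}\label{liouville}
Let $x\in C^m(K)$. There is an integer $n_0>0$ with the following property. If $n=n_0l^2$ for an integer $l>0$, if $\sigma$ is a section of $nL$ over $K$, and if $\beta$ is a minimal exponent of $\sigma$ at $x$, then
$$
nh_{\ol L}(x)+\sum_i\beta_ih_{\ol\omega}(x_i)\geq
-\sum_v\eps_v\log\|\sigma\|_{v,\sup}-3g\gamma n\sum_ia_i-O(1),
$$
where the last term does not depend on $l$, $\sigma$ or $\beta$.
\end{lema}

\begin{proof}
The coefficient of $t^\beta$ defines a nonzero element $\sigma_\beta$ of the fiber at $x$ of $nL+\sum\beta_ip_i^*\omega$. The left side above is $-\sum\eps_v\log\|\sigma_\beta\|_v$. So it is enough to prove that
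\begin{equation}\label{cauchy}
\log\|\sigma_\beta\|_v\leq\log\|\sigma\|_{v,\sup}+3g\gamma_vn\sum_ia_i+e_v,
\end{equation}
for numbers $e_v$, almost all zero, that do not depend on $l$, $\sigma$ or $\beta$.

Since $3I-B>0$, we may choose a sufficiently divisible $n_0$ and write $n_0\ol L_s(3I-B)$ as a finite sum $\sum_k2\psi_k^*\ol\theta$, where each $\psi_k\colon C^m\to J$ is an integer combination of the maps $j\circ p_i$. Then $n\ol L_s(3I-B)=\sum_k2(l\psi_k)^*\ol\theta$. Fix finitely many sections generating $2\theta$. The maximum of their norms is bounded above and away from zero on $J(\CC_v)$, and equals $1$ for almost all $v$. Taking products of their pullbacks, we obtain for each $v$ a nonzero section $\tau$ of $nL_s(3I-B)$ with $\|\tau\|_{v,\sup}\leq e^{e_v}\|\tau(x)\|_v$, where the $e_v$ are as required.

The product $\sigma\tau$ lies in $E_1\otimes\cdots\otimes E_m$, where $E_i:=H^0(C,3na_iM)\otimes\CC_v$ carries the supremum norm. It has $\beta$ as a minimal exponent, with coefficient $\sigma_\beta\tau(x)$.

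Let $E_i'\subseteq E_i$ consist of the sections vanishing to order at least $\beta_i$ at $x_i$. Taking the coefficient of $t_i^{\beta_i}$ is a linear map $\ell_i$ from $E_i'$ to the fiber of $3na_iM+\beta_i\omega$ at $x_i$. A nonzero section has at most $3gna_i$ zeros other than $x_i$. So, by \ref{adm}(b), the norm of $\ell_i$ is at most $\exp(3g\gamma_vna_i)$. Extend $\ell_i$ to $E_i$, increasing its norm by a factor as close to $1$ as we wish. This is possible in finite dimension, also when $v$ is finite.

The extended map is the coefficient of $t_i^{\beta_i}$ plus a linear combination of lower coefficients. Since $\beta$ is minimal, $\ell_1\otimes\cdots\otimes\ell_m$ takes $\sigma\tau$ to $\sigma_\beta\tau(x)$. Applying the $\ell_i$ one variable at a time, we get
$$
\|\sigma_\beta\|_v\,\|\tau(x)\|_v\leq
\exp\Big(3g\gamma_vn\sum_ia_i\Big)\|\sigma\|_{v,\sup}\|\tau\|_{v,\sup},
$$
and \eqref{cauchy} follows.
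\end{proof}

\begin{lema}\label{small}
There is a constant $c_1$ with the following property. Let $0<\lambda\leq1$, and put $T:=c_1m(3/\lambda)^mH\sum a_i$. Let $n$ be large and divisible. Then the sections of $nL$ over $K$ with norm at most $1$ at the finite places and at most $e^{nT}$ at the infinite ones span a subspace of codimension less than $\prod_i\lambda gna_i$.
\end{lema}

\begin{proof}
Put $\ol A:=\ol L_s(3I)$ and $\ol E:=\ol A-\ol L$. Then $A$ and $E$ are ample, and $\ol A$, $\ol E$ and $2\ol A-\ol E$ are nef. Since $\ol A=\sum3a_ip_i^*\ol M$, by \ref{adm}(a) we have
$$
e:=\frac{\ol A^{m+1}}{A^m}=\frac{3(m+1)\ol M^2}{2g}\sum_ia_i\leq cmH\sum_ia_i.
$$
Put $D_n:=n^mA^m/m!=\prod_i3gna_i$. Then $h^0(nL)\leq D_n+o(n^m)$.

The sections of $nL$ of norm at most $1$ at all finite places form a lattice of rank $[K:\QQ]h^0(nL)$. Endow it with the maximum of the archimedean supremum norms. Let $\rho_1\leq\rho_2\leq\cdots$ be its successive minima, and let $\chi$ be the logarithm of the volume of the unit ball divided by the covolume.

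Computing $n\ol L\cdot\ol A^m$ with a section of norm $\rho_1$, and using that $\ol A$ and $\ol E$ are nef, we find
$$
-A^m\log\rho_1\leq n\ol L\cdot\ol A^m\leq n\ol A^{m+1}.
$$
So $\log\rho_k+ne\geq0$ for every $k$.

On the other hand, Yuan's inequality (\cite{Y08}, Thm.~2.2) says that
$$
\frac\chi{[K:\QQ]}\geq
\frac{\ol A^{m+1}-(m+1)\ol A^m\ol E}{(m+1)!}\,n^{m+1}-o(n^{m+1}).
$$
(It is stated there for ample hermitian line bundles on a model, and passes to uniform limits of their metrics.) Since $\ol A^m\ol E\leq2\ol A^{m+1}$, the right side is at least $-2enD_n-o(n^{m+1})$. Minkowski's second theorem gives $\sum\log\rho_k\leq-\chi+O(n^m)$. Hence
$$
\sum_k(\log\rho_k+ne)\leq3[K:\QQ]enD_n+o(n^{m+1}).
$$
All terms are nonnegative, so at most $3[K:\QQ]eD_n/T+o(n^m)$ of the minima exceed $e^{nT}$. Choose $c_1$ such that $T>3e(3/\lambda)^m$. Then, for large $n$, this number is less than $[K:\QQ]\prod_i\lambda gna_i$.
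\end{proof}

\begin{teo}\label{vojta}
There is a constant $c_2$ with the following property. Let $0<\lambda\leq1/2$ be rational, and let $x_1,\dots,x_m\in C(\Qb)$ satisfy
$$
|x_1|^2\geq c_2(3/\lambda)^{m+1}H
\quad\text{and}\quad
|x_{i+1}|^2\geq(10g/\lambda)|x_i|^2\ \text{ for }i<m.
$$
Put $s_i:=1/|x_i|$. Let $B$ be a symmetric matrix such that $-I\leq B\leq I$ and $L_s(B)$ is big. Then
$$
\sum_{i,k}B_{ik}\frac{\langle x_i,x_k\rangle}{|x_i|\,|x_k|}\geq-(2g+1)\lambda m.
$$
\end{teo}

\begin{proof}
We will show that
\begin{equation}\label{goal}
\sum_{i,k}B_{ik}s_is_k\langle x_i,x_k\rangle+2g\lambda\sum_ia_i|x_i|^2
\geq-cm(3/\lambda)^mH\sum_ia_i.
\end{equation}
This suffices, because $a_i|x_i|^2=1$ and $\sum a_i\leq2/|x_1|^2$. By continuity, it is enough to prove \eqref{goal} for all rational $s$ and $B$ such that $a_i\geq(9g/\lambda)a_{i+1}$, $-I\leq B\leq I$ and $L_s(B)$ is big.

By Proposition~\ref{nef}, $L_s(B+\lambda I)$ is ample. Put $\ol L:=\ol L_s(B+2\lambda I)$ and $b_i:=\lambda gna_i$, where $n$ is large, divisible and of the form required in Lemma~\ref{liouville}. Write
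$$
nL=\sum_i(\lambda na_i+2)\,p_i^*M+\Big(nL_s(B+\lambda I)-2\sum_ip_i^*M\Big).
$$
The bundle in parentheses is globally generated. The bundle $(\lambda na_i+2)M$ has degree $b_i+2g$, so it separates jets of order less than $b_i$ at $x_i$. Thus the sections of $nL$ surject onto the quotient of its stalk at $x:=(x_1,\dots,x_m)$ by $(t_1^{b_1},\dots,t_m^{b_m})$. This quotient has dimension $\prod b_i$.

It follows that one of the sections $\sigma$ of Lemma~\ref{small} has a nonzero image in the quotient. So $\sigma$ has a minimal exponent $\beta$ at $x$ with $\beta_i<b_i$ for each $i$. Apply Lemma~\ref{liouville}, divide by $n$ and let $n$ grow. Since $h_{\ol\omega}\geq0$, we get
$$
h_{\ol L}(x)+\lambda g\sum_ia_ih_{\ol\omega}(x_i)\geq-T-3g\gamma\sum_ia_i.
$$
By \ref{metrics}, \ref{adm}(a) and \ref{adm}(c), this implies \eqref{goal}.
\end{proof}

\section{Lacunary sets}

Recall that $\delta(X)$ is the number of integers $k$ such that $2^k\leq|x|^2<2^{k+1}$ for some $x\in X$.

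\begin{teo}\label{main}
Let $r\geq1$, and let $X\subseteq C(\Qb)$ have rank at most $r$. Then:
\begin{enumerate}
\item There is no sequence $x_1,\dots,x_{1000r}$ in $X$ such that
$$
|x_1|^2\geq c_2(900g)^{100r+1}H\quad\text{and}\quad
|x_{i+1}|^2\geq3000g^2|x_i|^2\ \text{ for each }i.
$$
\item $\delta(X)\leq c_3+17000\,r\log_2g$.
\end{enumerate}
\end{teo}

\begin{proof}
Suppose there is a sequence as in (1). Apply Proposition~\ref{big} to the vectors $u_i:=j(x_i)/|x_i|$ and the weights $s_i:=1/|x_i|$. We obtain a subsequence with $m=100r$ terms and a matrix $B$. They satisfy the hypotheses of Theorem~\ref{vojta} for $\lambda:=1/(300g)$. Hence
$$
-\frac m{100}\geq\sum_{i,k}B_{ik}\langle u_i,u_k\rangle
\geq-\frac{2g+1}{300g}\,m\geq-\frac m{120},
$$
a contradiction.

We prove (2). By the uniform Bogomolov theorem (\cite{Y21}, Thm.~1.1), there are $c_4$ and $c_5$ such that at most $c_4$ points of $C(\Qb)$ have height at most $c_5H$. The heights between $c_5H$ and $c_2(900g)^{100r+1}H$ lie in at most $c+100r\log_2(900g)$ dyadic intervals.

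List in increasing order the dyadic intervals that contain a larger height of a point of $X$. Put $q:=\lceil\log_2(3000g^2)\rceil+1$, and pick such a point from every $q$th interval, starting with the first. Consecutive heights then have ratio at least $2^{q-1}\geq3000g^2$. So, by (1), the list has at most $1000rq$ entries.

Finally, $q\leq15.6\log_2g$ and $\log_2(900g)\leq11\log_2g$. Adding the three contributions gives (2).
\end{proof}

\begin{rmk}
If $C$ is defined over a number field $K$, the theorem applies to $X=C(K)$ with $r$ the rank of $J(K)$, because $(2g-2)j(x)\in J(K)$ for each $x\in C(K)$. (If that rank is zero, then $\delta(X)=0$.) It also applies to the points of $C$ in any translate of a subgroup of $J(\Qb)$ of rank $r-1$. Any $r$ points with heights in distinct dyadic intervals form a set of rank at most $r$ with $\delta(X)=r$. So the order of the bound in $r$ cannot be improved.
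\end{rmk}

\section{Rapidly increasing sequences}

\begin{lema}\label{partition}
Let $Q\geq0$ be an $m\times m$ matrix. Assume that $\{1,\dots,m\}$ is the disjoint union of $g$ possibly empty sets $S_t$ with $\det Q_{S_t}\neq0$. Then there is $0<\eps\leq1$, depending only on $g$ and $Q$, such that $L_s(Q-\eps I)$ is big for all weights $s$.
\end{lema}

\begin{proof}
Let $\eta_1,\dots,\eta_g$ be an orthonormal basis of the holomorphic forms on $C$. For any symmetric $B$, the class of $L(B)$ is represented by
$$
\frac{\sqrt{-1}}2\sum_t\sum_{i,k}B_{ik}\,p_i^*\eta_t\wedge p_k^*\ol{\eta_t}.
$$
Its $m$th power has density $m!\det\big(B_{ik}\sum_t\eta_t(x_i)\ol{\eta_t(x_k)}\big)$. Expand the determinant and integrate. By orthonormality, only the terms in which $t$ is constant on each cycle of the permutation survive. Therefore
$$
L_s(B)^m=m!\prod_ia_i\sum_{(T_1,\dots,T_g)}\ \prod_{t=1}^g\det B_{T_t},
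$$
the sum running over the ordered partitions of $\{1,\dots,m\}$ into $g$ possibly empty sets.

Thus $L_s(Q)^m>0$. By polarization, the ratio of $L_s(Q)^{m-1}L_s(I)$ to $L_s(Q)^m$ depends only on $g$ and $Q$. Now apply Siu's inequality.
\end{proof}

Call a sequence $x_1,\dots,x_n$ in $C(\Qb)$ \emph{$\kappa$-increasing} if $|x_1|^2\geq\kappa H$ and $|x_{i+1}|^2\geq\kappa|x_i|^2$ for each $i<n$.

\begin{teo}\label{exact}
Let $r\geq1$, and put $\ell:=r+\lfloor(r-1)/(g-1)\rfloor$. Then:
\begin{enumerate}
\item There is $\kappa$, depending only on $g$ and $r$, such that every $\kappa$-increasing sequence of rank at most $r$ has at most $\ell$ terms.
\item For every $C$ and every $\kappa$, there is a $\kappa$-increasing sequence of rank at most $r$ with $\ell$ terms.
\end{enumerate}
\end{teo}

\begin{proof}
Suppose (1) fails. Then, for arbitrarily large $\kappa$, there is a $\kappa$-increasing sequence $x_1,\dots,x_{\ell+1}$ of rank at most $r$ on some curve of genus $g$. View the $j(x_i)/|x_i|$ as unit vectors in $\RR^r$. We may assume that they converge, as $\kappa$ grows, to vectors $u_1,\dots,u_{\ell+1}$. For a set $S$ of indices, let $\rho(S)$ be the rank of $(u_i)_{i\in S}$.

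Since $(g-1)(\ell+1)\geq gr$, there is a minimal nonempty $S$ such that $(g-1)|S|\geq g\rho(S)$. Let $Q$ be the orthogonal projection of $\RR^S$ onto the space of linear relations among the $u_i$ with $i\in S$. For each nonempty $T\subseteq S$, the columns of $Q$ indexed by $T$ have rank
$$
|T|-\rho(S)+\rho(S\smallsetminus T)
\geq|T|-\frac{g-1}g\big(|S|-|S\smallsetminus T|\big)=\frac{|T|}g,
$$
by the minimality of $S$. By Edmonds' theorem \cite{E}, these inequalities imply that the columns of $Q$ can be partitioned into $g$ linearly independent sets. Since $Q\geq0$, the corresponding principal minors are nonzero.

Let $\eps$ be given by Lemma~\ref{partition}, and put $B:=Q-\eps I$. Then $\sum B_{ik}\langle u_i,u_k\rangle=-\eps|S|$. For large $\kappa$, this contradicts Theorem~\ref{vojta}, applied with a fixed rational $\lambda<\eps/(2g+1)$.

We prove (2). Put $k:=\ell-r$ and $m:=gk+1$. It is enough to find a $\kappa$-increasing sequence with $m$ terms and rank at most $m-k$. Indeed, we may then append $\ell-m=r-(m-k)\geq0$ points of large height. This is clear if $k=0$, so assume $k\geq1$.

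Let $\Phi$ be a $k\times m$ integer matrix with all maximal minors nonzero. Let $Q$ be a positive multiple of $\Phi^T\Phi$ with $Q\leq I$. We indicate the removal of the $i$th row and column by the superscript $(i)$. Each $Q^{(i)}$ satisfies the hypothesis of Lemma~\ref{partition}. So, by Proposition~\ref{nef}, there is $\eps>0$ such that all the $L_s(Q^{(i)}-\eps I)$ are nef whenever the ratios $a_i/a_{i+1}$ are large enough. Fix integer weights for which this holds and $a_i/a_{i+1}>\kappa/\eps$.

Consider the map
$$
\psi\colon C^m\longrightarrow J^k;\qquad
x\mapsto\Big(\sum_i\Phi_{ti}s_ij(x_i)\Big)_{t=1,\dots,k}.
$$
The class $L_s(Q)$ is the pullback under $\psi$ of an ample class, and it is ample on $C^{m-1}\times\{\mathrm{pt}\}$. As $m-1=\dim J^k$, the map $\psi$ is surjective. Hence there is a nonconstant map $f\colon\Gamma\to\psi^{-1}(0)$ from a smooth projective curve over $\Qb$.

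Define a symmetric matrix $Z$ by requiring that $\deg f^*L_s(B)=\tr(BZ)$ for all symmetric $B$. Then $Z\geq0$ and $Z_{ii}=ga_i\deg f_i$. Since $\tr(QZ)=0$, we have $QZ=0$. Therefore, for each $i$,
$$
Z_{ii}\geq Q_{ii}Z_{ii}=\tr\big(Q^{(i)}Z^{(i)}\big)\geq\eps\sum_{t\neq i}Z_{tt},
$$
where the last inequality holds by nefness. It follows that no $f_i$ is constant, and that
$$
\frac{\deg f_{i+1}}{\deg f_i}\geq\eps\,\frac{a_i}{a_{i+1}}>\kappa.
$$
As the height of $z\in\Gamma(\Qb)$ tends to infinity, so does $|f_1(z)|^2$, and $|f_{i+1}(z)|^2/|f_i(z)|^2$ tends to $\deg f_{i+1}/\deg f_i$. So $f_1(z),\dots,f_m(z)$ is $\kappa$-increasing for suitable $z$. Its rank is at most $m-k$, because $\psi(f(z))=0$.
\end{proof}

\begin{thebibliography}{ACGH}

\bibitem[ACGH]{ACGH} E.~Arbarello, M.~Cornalba, P.~Griffiths and J.~Harris, \emph{Geometry of algebraic curves, I}, Springer, 1985.

\bibitem[BSS]{BSS} J.~Batson, D.~Spielman and N.~Srivastava, \emph{Twice-Ramanujan sparsifiers}, SIAM J. Comput. 41 (2012).

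\bibitem[B]{B} E.~Bombieri, \emph{The Mordell conjecture revisited}, Ann. Scuola Norm. Sup. Pisa 17 (1990).

\bibitem[CHM]{CHM} L.~Caporaso, J.~Harris and B.~Mazur, \emph{Uniformity of rational points}, J. Amer. Math. Soc. 10 (1997).

\bibitem[DGH]{DGH} V.~Dimitrov, Z.~Gao and P.~Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. 194 (2021).

\bibitem[E]{E} J.~Edmonds, \emph{Minimum partition of a matroid into independent subsets}, J. Res. Nat. Bur. Standards 69B (1965).

\bibitem[EV]{EV} H.~Esnault and E.~Viehweg, \emph{Dyson's lemma for polynomials in several variables (and the theorem of Roth)}, Invent. Math. 78 (1984).

\bibitem[F84]{F84} G.~Faltings, \emph{Calculus on arithmetic surfaces}, Ann. of Math. 119 (1984).

\bibitem[F91]{F91} G.~Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. 133 (1991).

\bibitem[K]{K} L.~K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.10272.

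\bibitem[L]{L} R.~Lazarsfeld, \emph{Positivity in algebraic geometry, I and II}, Springer, 2004.

\bibitem[MSS]{MSS} A.~Marcus, D.~Spielman and N.~Srivastava, \emph{Interlacing families II: mixed characteristic polynomials and the Kadison--Singer problem}, Ann. of Math. 182 (2015).

\bibitem[M]{M} D.~Mumford, \emph{A remark on Mordell's conjecture}, Amer. J. Math. 87 (1965).

\bibitem[N]{N} M.~Nakamaye, \emph{Dyson's lemma and a product theorem}, Invent. Math. 121 (1995).

\bibitem[O1]{O1} OpenAI, \emph{The abelian Zilber--Pink conjecture}, preprint, September 2026.

\bibitem[O2]{O2} OpenAI, \emph{Vojta's conjecture and strong Bombieri--Lang}, preprint, December 2026.

\bibitem[R00]{R00} G.~R\'emond, \emph{D\'ecompte dans une conjecture de Lang}, Invent. Math. 142 (2000).

\bibitem[R05]{R05} G.~R\'emond, \emph{In\'egalit\'e de Vojta g\'en\'eralis\'ee}, Bull. Soc. Math. France 133 (2005).

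\bibitem[S]{S} M.~Stoll, \emph{Uniform bounds for the number of rational points on hyperelliptic curves of small Mordell--Weil rank}, J. Eur. Math. Soc. 21 (2019).

\bibitem[V]{V} P.~Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. 133 (1991).

\bibitem[W]{W} R.~Wilms, \emph{New explicit formulas for Faltings' delta-invariant}, Invent. Math. 209 (2017).

\bibitem[YYZ]{YYZ} J.~Yu, X.~Yuan and S.~Zhou, \emph{Quantitativity on the number of rational points in the Mordell conjecture}, arXiv:2602.01820.

\bibitem[Y08]{Y08} X.~Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).

\bibitem[Y21]{Y21} X.~Yuan, \emph{Arithmetic bigness and a uniform Bogomolov-type result}, arXiv:2108.05625.

\bibitem[Z93]{Z93} S.~Zhang, \emph{Admissible pairing on a curve}, Invent. Math. 112 (1993).

\bibitem[Z95]{Z95} S.~Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).

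\end{thebibliography}

\end{document}
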